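\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\CM}{\lambda_{\rm CM}}
\newcommand{\eps}{\varepsilon}
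\newcommand{\vp}{\varphi}
\newcommand{\E}{\mathrm{E}}
\newcommand{\J}{\mathrm{J}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[Quasi-projectivity of the moduli space of K-stable varieties]{K-stability as GIT stability, and quasi-projectivity of the moduli space of K-stable varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a uniformly K-polystable polarized klt pair is polystable, in the original sense of Mumford, with respect to the CM line bundle. As a consequence, uniformly K-stable polarized klt pairs with fixed index and numerical invariants have a quasi-projective moduli scheme, and the CM line bundle is ample on all of it. The polarization is arbitrary. The proof is algebraic, and the invariants it uses are pulled back from moduli spaces of stable pairs.
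\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mumford created Geometric Invariant Theory (GIT) in order to construct moduli spaces of polarized varieties as quasi-projective schemes \cite{MFK}. After the case of curves, this program was carried out by Viehweg \cite{Vie95} for polarized manifolds with semi-ample canonical bundle. For singular varieties of general type, GIT was replaced by the Minimal Model Program. The resulting KSBA moduli space is projective \cite{Kol23,Fuj18,KP17,PX17}.

Beyond these cases there are obstructions. Koll\'ar \cite{Kol06} found moduli spaces of polarized manifolds that are not quasi-projective, so a stability condition is needed. The classical condition, asymptotic Chow stability, is not the right one. It fails for some KSBA stable varieties \cite{WX14} and for some K\"ahler--Einstein Fano manifolds \cite{OSY12}.

Differential geometry suggests K-stability instead. Fujiki and Schumacher \cite{FS90} showed that on a moduli space of manifolds with constant scalar curvature K\"ahler (cscK) metrics, the Weil--Petersson form is the curvature of a line bundle. Tian \cite{Tia97} introduced this \emph{CM line bundle} $\CM$ as a linearization for a stability problem. It is not ample on the Hilbert scheme \cite{FR06}, so the Hilbert--Mumford criterion does not produce invariant sections. Li, Wang and Xu \cite{LWX18} proved by analytic means that the moduli space of K\"ahler--Einstein Fano manifolds is quasi-projective, and they pointed out that they did not know how to deduce this directly from stability. The general expectation is Odaka's \emph{K-moduli conjecture} \cite{Oda12} (see \cite[Conjecture 1.1]{Hat26}): K-polystable polarized varieties should form a quasi-projective scheme with ample CM line bundle.

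For log Fano pairs the conjecture is now a theorem. The ampleness is due to Xu and Zhuang \cite{XZ20}, following Codogni and Patakfalvi \cite{CP21} and completed by \cite{LXZ22}; see \cite{Xu25}. Much less is known for other polarizations. Dervan and Naumann \cite{DN18} constructed the moduli space of cscK manifolds as a complex analytic space. Hattori proved positivity of $\CM$ on proper families of specially K-stable varieties \cite{Hat23}, and on the normalization of certain moduli spaces of Calabi--Yau fibrations \cite{Hat26}. Dervan \cite{Der25} showed that the cscK condition is very general, and Zariski openness is listed as an open problem in \cite[\S7]{BJ26}.

In this paper we treat all polarized klt pairs at once. Fix positive integers $n,r$ and rational numbers $v_0,u_0$. Let $\cP$ be the stack of triples $(X,\Delta;L)$, where $(X,\Delta)$ is a complex projective klt pair of dimension $n$, $r(K_X+\Delta)$ is Cartier, and $L$ is an ample line bundle with $L^n=v_0$ and $(K_X+\Delta)\cdot L^{n-1}=u_0$. It is of finite type (Lemma \ref{bounded}). Following Mumford, call $x\in\cP$ \emph{semistable} if a positive multiple of $\CM$ has a section $\theta$ with $\theta(x)\neq0$ such that $\{\theta\ne0\}$ is cohomologically affine, that is, its preimage in the usual parameter space of embedded triples is affine. The semistable points form an open substack $\cP^{ss}$. It has a quasi-projective good moduli space, on which $\CM$ descends to an ample $\QQ$-line bundle (\cite[Theorem 1.10]{MFK}, \cite[Theorem 11.5]{Alp13}). The difficulty is to show that $\cP^{ss}$ has any points. This is our main result.

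\begin{thm}\label{main}
Every uniformly K-polystable point of $\cP$ is a closed point of $\cP^{ss}$. Consequently, if $\cM\subset\cP$ is a locally closed substack whose closed points are uniformly K-polystable, then $\cM$ has a quasi-projective good moduli space, and $\CM$ descends to an ample $\QQ$-line bundle on it.
\end{thm}

Uniform K-polystability (Definition \ref{defK}) is also called reduced uniform K-stability. It holds for all polarized cscK manifolds \cite{His16,Li22}, and it characterizes them \cite{Tru26}. It also holds for all K-polystable log Fano pairs \cite{LXZ22}. Applied to the open substack of K-semistable log Fano pairs, Theorem \ref{main} therefore recovers the quasi-projectivity theorem of \cite{LWX18} and the ampleness theorem of \cite{XZ20}. In the stable case we obtain the K-moduli conjecture for uniformly K-stable klt pairs.

\begin{thm}\label{moduli}
The uniformly K-stable points form an open substack of $\cP$. After the scalar automorphisms of $L$ are removed, it is a separated Deligne--Mumford stack. Its coarse moduli space is a quasi-projective scheme on which $\CM$ is ample.
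\end{thm}

We do not pass to the normalization, to the reduction, or to a proper subspace. For non-proper spaces this is a real issue, as the examples of \cite{Kol06} show. What we do not prove is described in Section \ref{remarks}.

Both theorems come from a new GIT problem. Write $K=K_X+\Delta$ and $P=L-\eps K$ with $\eps$ small, and let $m$ be large and divisible. For $s\in V=H^0(X,mP)$ outside a set of codimension two, $(X,\Delta+\frac1{\eps m}\dv s)$ is a KSBA stable pair with log canonical class $L/\eps$. Sections of the ample line bundle on the KSBA moduli space therefore pull back to \emph{polynomials} on $V$. These polynomials replace the Chow form. Let $w(\chi)$ be their Hilbert--Mumford weight at a filtration $\chi$ of $V$, and let $\sigma_{\eps,m}=\inf w/\J_m$ be the corresponding GIT stability threshold (Section \ref{s-cov}). Let $\sigma$ be the K-stability threshold (Section \ref{s-na}).

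\begin{thm}\label{threshold}
There is a constant $C$ such that, for all small $\eps\in1/\mathbb N$ and all sufficiently divisible $m$, we have on all of $\cP$
\[
|\min(\sigma_{\eps,m},1)-\min(\sigma,1)|\le C\eps .
\]
\end{thm}

The argument goes as follows. First, the weight $w(\chi)$ is computed by a KSBA limit, and this limit is a test configuration of $(X,L)$. Second, $w(\chi)$ is compared with the Mabuchi functional of that test configuration. Third, the linearization, which is only close to $\CM$, is corrected to be exactly $\CM$ at a small cost in weight. Finally, Kempf's theorem produces the invariant sections.

Several ideas come from earlier work. The second step is modelled on the $K^\beta$-energy of Darvas and Zhang \cite{DZ25}, where the entropy is replaced by the energy of an envelope. The new point is that a variant of this quantity is an actual GIT weight. Discriminants were used to study the Mabuchi functional by Paul \cite{Pau12}. Our uniform approximations follow \cite{BBJ21,BL22}. The third step uses Viehweg's fibre product trick \cite{Vie95} and a perturbation of the boundary in the spirit of \cite{CP21}.

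Section \ref{s-pre} fixes notation, and Section \ref{s-alpha} draws two consequences from a bound on the $\alpha$-invariant. The first three steps occupy Sections \ref{s-cov}, \ref{s-mab} and \ref{s-lin}. Theorems \ref{main} and \ref{moduli} are proved in Section \ref{s-proof}. Two counting lemmas are postponed to Section \ref{s-app}.

\section{Polarized pairs and their test configurations}\label{s-pre}

\subsection{The stack $\cP$}
An object of $\cP$ over $S$ consists of a flat projective morphism $f:X\to S$ with normal connected fibres, a K-flat relative Mumford divisor $D$, and an $f$-ample line bundle $L$. With $\Delta=D/r$ and $K=K_{X/S}+\Delta$, we require that $rK$ is Cartier and that the fibres are klt with the given invariants. For K-flatness see \cite[Chapter 7]{Kol23}. We use that K-flat divisors are parametrized by a separated scheme, that they have Chow forms, and that relative Cartier divisors are K-flat. As in \cite[Chapter 7]{Xu25}, $\cP$ is an algebraic stack.

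\begin{lem}\label{bounded}
$\cP$ is of finite type.
\end{lem}
\begin{proof}
By the cone theorem, the Cartier divisor $G=r(K+(2n+1)L)$ is ample, and so is $2G-K$. By effective base point freeness \cite{Kol93}, vanishing and Castelnuovo--Mumford regularity, $bG$ and $b(G+L)$ are very ample for all $b\ge b_0(n)$. The Khovanskii--Teissier inequalities bound all the numbers $G^i\cdot L^{n-i}$. Hence $X$ is bounded. Adjunction on a curve section bounds the degree of $D$. Finally, $L$ is an integral combination of four very ample divisors of bounded degree.
\end{proof}

We treat one connected component of $\cP$ at a time, and we fix an integer $c\ge1$ such that $cL\pm K$ is ample on every fibre.

A \emph{level} is a pair $(\eps,m)$, with $1/\eps>c$ an integer and $m$ a multiple of $r/\eps$. We put
\[
P=L-\eps K,\qquad V=f_*(mP),\qquad N=\operatorname{rank}V .
\]
The phrase \emph{at every large level} means: for all small $\eps$ and all $m$ divisible by a suitable $m_0(\eps)$. In particular, the multiples of $mP$ are very ample with no higher cohomology. Constants written $C$ or $O(\cdot)$ depend neither on the level nor on the point of $\cP$, unless stated otherwise.

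Let $Z$ parametrize points of $\cP$ together with a projective frame of $V$. It is a separated algebraic space, because Hilbert schemes, spaces of K-flat divisors and Picard schemes of integral fibres are separated. The quotient $[Z/\mathrm{PGL}_N]$ is $\cP$ with the scalar automorphisms removed.

\subsection{The CM line bundle}
We write $\QQ$-line bundles additively. The scalar automorphisms of $L$ act on each $\QQ$-line bundle over $\cP$ with some weight, which we call its \emph{scalar weight}. Those of scalar weight zero are the linearized $\QQ$-line bundles on $Z$.

For $a\in\mathbb Z$ and $b\in r\mathbb Z$ let $d(a,b)=\det Rf_*(aL+bK)\in\operatorname{Pic}(\cP)_\QQ$, and let $h(a,b)$ be the Euler characteristic on a fibre. The function $d$ is a polynomial of degree at most $n+1$. Its top-degree part is $\langle(aL+bK)^{n+1}\rangle/(n+1)!$, where the brackets denote the Deligne pairing (\cite{Duc05}, \cite[Appendix A]{BE21}). For relatively ample $G=aL+bK$ put
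\[
e_m(G)=\frac{d(ma,mb)}{m\,h(ma,mb)},\qquad e(G)=\lim_{m\to\infty}e_m(G)=\frac{\langle G^{n+1}\rangle}{(n+1)(G^n)} .
\]
Both have scalar weight $a$. With $\bar S=-n(K\cdot L^{n-1})/(L^n)$, the CM line bundle is
\[
\CM=\frac{d}{dt}\Big|_{t=0}e(L+tK)=\frac{\langle K,L^n\rangle}{(L^n)}+\bar S\,e(L).
\]
Let $\cT$ be the $\QQ$-span of the classes $d(a,b)-a\,h(a,b)\,e(L)$. It is finite-dimensional, and it is already spanned by the values on any Zariski dense set of pairs $(a,b)$. It contains $e_m(G)-ae(L)$, $e(G)-ae(L)$ and $\CM$. In $\cT$ we have
\begin{equation}\label{limit}
\lambda_{\eps,m}:=\eps^{-1}\big(e(L)-e_m(P)\big)\longrightarrow\CM\qquad\text{as $m\to\infty$ and then $\eps\to0$.}
\end{equation}

\subsection{Stable pairs}
We use the following results.

\begin{thm}[{\cite[Theorem 8.2]{Kol23}, \cite{Fuj18,KP17,PX17}}]\label{ksba}
Fix a dimension, a volume and rational coefficients $a_i$. The KSBA stable families $(X,B=\sum a_iD_i)\to S$ form a proper Deligne--Mumford stack $\cK$ with projective coarse moduli space. The $\QQ$-line bundle $\Lambda=e(K_{X/S}+B)$ is ample on this coarse space. If $S$ is a normal projective variety, then $K_{X/S}+B$ is nef.
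\end{thm}

Adding relative Cartier divisors with rational coefficients to a family in $\cP$ gives such a family, provided that the fibres remain klt and the log canonical class is ample.

\subsection{Non-Archimedean functionals}\label{s-na}
We follow \cite{BHJ17,BJ22}. Fix $(X,\Delta;L)\in\cP$. The letter $v$ denotes a valuation $a\cdot\ord_F$, with $a\in\QQ_{\ge0}$ and $F$ a divisor over $X$. We write $A(v)$ for its log discrepancy. Its $\mathbb G_m$-invariant extension to $X\times\bA^1$ with $t\mapsto1$ is denoted $\tilde v$, and has log discrepancy $A(v)+1$.

Let $G$ be an ample $\QQ$-line bundle. A \emph{filtration} of $H^0(mG)$ is a $\QQ$-valued function $\chi$ on nonzero sections that has an adapted basis $(e_i)$, meaning $\chi(\sum c_ie_i)=\min\{\chi(e_i):c_i\ne0\}$. Let $\bar\chi$ be the mean of the $\chi(e_i)$, and put
\[
S_m(\chi)=\frac{\bar\chi}m,\qquad \J_m(\chi)=\frac{\max\chi-\bar\chi}m,\qquad \vp_\chi(v)=\frac1m\max_i\big(\chi(e_i)-v(e_i)\big).
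\]
Let $\cH(G)$ be the set of functions $\vp_\chi$, for all $m$ such that $mG$ is globally generated. Its elements correspond to normal ample test configurations of $(X,G)$.

On an equivariant model dominating $X\times\PP^1$, a function $\vp\in\cH(G)$ gives a relatively semi-ample class $G_\vp=G+D_\vp$ with $D_\vp$ vertical. If $F$ is a component of the central fibre with multiplicity $b_F$, then $\ord_F=b_F\tilde v_F$ for some $v_F$, and $F$ has coefficient $b_F\vp(v_F)$ in $D_\vp$. We put
\[
\E(\vp)=\frac{G_\vp^{n+1}}{(n+1)(G^n)},\qquad \MA(\vp)=\sum_F\frac{b_F\,(G_\vp^n\cdot F)}{(G^n)}\,\delta_{v_F},\qquad \J(\vp)=\sup\vp-\E(\vp).
\]
The supremum is attained at the trivial valuation. For $\psi\in\cH(L)$ the Mabuchi functional is
\[
\M(\psi)=\Ent(\psi)+\frac{K\cdot L_\psi^n}{(L^n)}+\bar S\,\E(\psi),\qquad\Ent(\psi)=\int A\,\MA(\psi)\ge0 .
\]
Replacing $t$ by $t^e$ multiplies filtrations and all these functionals by $e$. Our statements are homogeneous, so we rescale freely. We need four standard facts.

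\begin{enumerate}[(P1)]
\item $\E$ is increasing, $\E(\vp+a)=\E(\vp)+a$, and $\E(\vp')-\E(\vp)\le\int(\vp'-\vp)\MA(\vp)$.
\item Define $\chi_q(s)=\inf_v(v(s)+q\vp(v))$ on $H^0(qG)$. For divisible $q$ we have $\vp=\vp_{\chi_q}$, and $S_q(\chi_q)\to\E(\vp)$.
\item If $\vp'\le\vp$ on the support of $\MA(\vp)$, then $\vp'\le\vp$ everywhere. Indeed, the support corresponds to the central components of the normal ample model of $\vp$, and regularity of a section is checked along them.
\item If $\psi\in\cH(L)$ and $\psi\le0$, then $|L_\psi^i\cdot K^j\cdot L^{n+1-i-j}|\le C|\E(\psi)|$. Indeed, $-D_\psi$ is effective and $cL\pm K$ is nef, so these numbers are controlled by the $L_\psi^i\cdot L^{n+1-i}$, which decrease with $i$ from $0$ to $L_\psi^{n+1}$.
\end{enumerate}

The \emph{K-stability threshold} is $\sigma=\inf\M(\psi)/\J(\psi)$, taken over nonconstant $\psi\in\cH(L)$. By (P4), $\sigma\ge-C$.

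Let $\TT\subset\operatorname{Aut}(X,\Delta,L)$ be a torus and $\xi$ a rational cocharacter. The \emph{twist} $\chi_\xi$ of a $\TT$-invariant filtration is obtained by adding $\langle\alpha,\xi\rangle$ on the $\alpha$-eigenspace. Through (P2), this also defines the twist $\psi_\xi$ of a $\TT$-invariant $\psi\in\cH(L)$.

\begin{defn}[\cite{BHJ17,Der16,His16}]\label{defK}
The triple is \emph{uniformly K-stable} if $\sigma>0$. It is \emph{uniformly K-polystable} if there are a torus $\TT$ and $\sigma_0>0$ such that $\M(\psi)\ge\sigma_0\inf_\xi\J(\psi_\xi)$ for all $\TT$-invariant $\psi\in\cH(L)$.
\end{defn}

\section{Consequences of a bound on the $\alpha$-invariant}\label{s-alpha}

The points of $\cP$ are covered by finitely many families that admit fibrewise log resolutions $\pi:Y\to X$. The coefficients of the crepant boundaries on $Y$ stay away from $1$, so
\begin{equation}\label{AY}
A_Y(v)\le C A(v).
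\end{equation}
On $Y$, the value $v(s)$ is at most $A_Y(v)$ times the maximal multiplicity of $\dv s$, and this multiplicity is bounded by a degree. So for each $G=aL+bK$ there is $\alpha_G>0$, independent of the point of $\cP$, such that
\begin{equation}\label{alpha}
v(s)\le k\,A(v)/\alpha_G\qquad\text{for all }0\neq s\in H^0(X,kG).
\end{equation}
Since $2L-P$ is ample, $\alpha:=\alpha_{2L}$ works for $G=P$, whatever $\eps$ is.

The next lemma is a finite-level algebraic form of the Moser--Trudinger inequality.

\begin{lem}\label{MT}
For each $\delta>0$ there is an integer $T(\delta)$, independent of $\eps$, such that the following holds once $m$ is sufficiently divisible in terms of $\eps$ and $\delta$. Let $\chi$ be a filtration of $V_x$, where $x\in\cP$, and let $F\subset V_x$ be the subspace on which $\chi\ge\max\chi-mT(\delta)\J_m(\chi)$. Then for each $v$ there is $0\ne s\in F$ with $v(s)\le\delta mA(v)$. In particular:
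\begin{enumerate}
\item $\vp_\chi\ge\max\chi/m-T(\delta)\J_m(\chi)-\delta A$.
\item Suppose that $0<\gamma<m$, that $\gamma\delta\le1/4$, and that $(X,\Delta')$ is a pair whose log discrepancy is at least $A/2$. Then $(X,\Delta'+\frac\gamma m\dv s)$ is klt for general $s\in F$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\eta=\min(\delta\alpha,\frac12)$ and take $T(\delta)\ge2\eta^{-n}$. Fix $\ell$ such that $\ell P$ is very ample on all fibres, and let $k$ be the largest multiple of $\ell$ with $k\le\eta m$. Choose $s_0\in H^0((m-k)P)$ with $v(s_0)=0$. For large $m$, the subspace $s_0\cdot H^0(kP)$ has dimension at least $\eta^nN/2$. On the other hand $\sum_i(\max\chi-\chi(e_i))=Nm\J_m(\chi)$, so $F$ has codimension less than $N/T(\delta)$. The two subspaces therefore share a nonzero $s$, and $v(s)\le kA(v)/\alpha\le\delta mA(v)$.

Statement (1) is immediate. Statement (2) follows from Bertini's theorem on a log resolution of the base ideal of $F$.
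\end{proof}

\begin{lem}\label{pencil}
At every large level, let $\gamma\le1/\eps$ and let $\Delta'$ be as in Lemma \ref{MT}. The set of $s\in V_x$ for which $s=0$ or $(X,\Delta'+\frac\gamma m\dv s)$ is not klt has codimension at least two.
\end{lem}
\begin{proof}
This set is a closed cone, so it suffices to find a plane that meets it only at $0$. Take $s_0\in H^0((m-\ell)P)$ general, so that $v(s_0)\le A(v)$ for all $v$. Every nonzero $s\in s_0\cdot H^0(\ell P)$ satisfies $v(s)\le(1+\ell/\alpha)A(v)$. For large $m$ this gives $\frac\gamma mv(s)\le A(v)/4$.
\end{proof}

\section{Covariants from stable pairs}\label{s-cov}

\subsection{Covariants}
Fix a large level.

\begin{defn}
Let $\lambda$ be a $\QQ$-line bundle on $\cP$ of scalar weight zero. A \emph{covariant of class $\lambda$} consists of a finite-dimensional space $W\subset H^0(\cP,(V^*)^{\otimes d}\otimes\cN)$ without common zeros, where $\cN$ is a line bundle, together with $k\in\QQ_{>0}$ such that
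\[
k\lambda=\cN-dm\,e_m(P).
\]
Its \emph{weight} at a filtration $\chi$ of $V_x$ is
\[
\frac1k\max\Big\{\sum_{l=1}^d(\chi(s_l)-\bar\chi)\ :\ \theta(s_1\otimes\dots\otimes s_d)\ne0\text{ for some }\theta\in W\Big\}.
\]
\end{defn}

A covariant defines an $\mathrm{SL}_N$-equivariant morphism
\[
\Theta:Z\to\PP\big(W^*\otimes(\CC^{N*})^{\otimes d}\big),\qquad\Theta^*\cO(1)=k\lambda ,
\]
and its weight is the Hilbert--Mumford weight of $\Theta(z)$, positive for stable points. Taking tensor products and rescaling $k$, we can form positive rational combinations of covariants. Classes and weights then combine linearly, and the fibres of the new morphism are the intersections of the old fibres. The weight of any covariant is at least $-C'\J_m$, for a constant $C'$ that may depend on the covariant.

Let $\gamma\le1/\eps$ be a positive rational number such that $K+\gamma P$ is ample. Let $\cU_\gamma$ be the open substack of the total space of $V$ on which $s\neq0$ and the pair $(X,B)$ is klt, where $B=\Delta+\frac\gamma m\dv s$. This gives a morphism $\kappa:\cU_\gamma\to\cK$. The section $s$ identifies $K_{X/S}+B$ with $K+\gamma P$, so $\kappa^*\Lambda=e(K+\gamma P)$.

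\begin{lem}\label{fromU}
\begin{enumerate}
\item $\cU_\gamma$ is a separated Deligne--Mumford stack, and $e(K+\gamma P)$ is ample on its coarse moduli space.
\item Let $\mu$ be a $\QQ$-line bundle on $\cP$ of scalar weight $\omega$ that is semi-ample on $\cU_\gamma$. Then there is a covariant of class $\mu-\omega\,e_m(P)$. If $\gamma\delta\le1/4$, its weight is at least $-\omega T(\delta)\J_m$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The marked pair $(X,B)$ determines $mL$, and hence determines $L$ up to finitely many choices. The choice of $s$ cuts the scalar automorphisms down to $\mu_m$. So $\kappa$ is quasi-finite. It is separated, because the relative Picard scheme is separated and $s$ is nonzero on every fibre. The induced map of coarse spaces is thus quasi-affine, and Theorem \ref{ksba} applies.

(2) Take sections of $k\mu$ that generate it on $\cU_\gamma$. By Lemma \ref{pencil}, the complement of $\cU_\gamma$ has codimension at least two in each fibre of the vector bundle $V\to\cP$. The structure sheaf has depth at least two along this complement, so the sections extend to $V$. They are therefore polynomials in $s$. Invariance under scalars makes them homogeneous of degree $d=k\omega/m$, and so they form a covariant of the stated class.

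By Lemma \ref{MT}(2), one of these polynomials does not vanish on $F$. Since $\chi-\bar\chi\ge-mT(\delta)\J_m(\chi)$ on $F$, the bound on the weight follows.
\end{proof}

Now take $\gamma=1/\eps$, so that $K+\gamma P=L/\eps$, and pull back the sections of a very ample multiple $k\Lambda$. We call the result the \emph{basic covariant}. Its class is $\lambda_{\eps,m}$. We write $w$ for its weight, and we put
\[
\sigma_{\eps,m}(x)=\inf\{w(\chi)/\J_m(\chi):\chi\text{ a nonconstant filtration of }V_x\}.
\]

\subsection{The weight of the basic covariant}

\begin{prop}\label{weight}
For each filtration $\chi$ of $V_x$ there is a unique $\psi_\chi\in\cH(L)$ such that
\begin{equation}\label{env}
\psi_\chi\le\vp_\chi+\eps A,\qquad\text{with equality on the support of }\MA(\psi_\chi).
\end{equation}
Moreover
\begin{equation}\label{wformula}
w(\chi)=\eps^{-1}\big(\E(\psi_\chi)-S_m(\chi)\big).
\end{equation}
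If $\chi$ is $\TT$-invariant, then so is $\psi_\chi$, and $\psi_{\chi_\xi}=(\psi_\chi)_\xi$.
\end{prop}
\begin{proof}
Uniqueness follows from (P3). For existence we may assume that $\chi$ takes integer values. Put $s_t=\sum c_it^{-\chi(e_i)}e_i$ with very general $c_i\in\CC$. Since $\cK$ is proper, after replacing $\chi$ by a multiple the pair $(X,\Delta+\frac1{\eps m}\dv s_t)$ over $\CC(\!(t)\!)$ extends to a stable family $(\cX,B)$ over $\CC[\![t]\!]$. The $c_i$ remain general for this multiple. The scheme $\cX$ is normal, $\cX_0$ is reduced, and $(\cX,B+\cX_0)$ is lc. Using $s_t$, we regard $\mathcal L=\eps(K_{\cX}+B)$ as an ample extension of $L$.

Let $\mathfrak a$ be the fractional ideal on $X\times\bA^1$ generated by the $t^{-\chi(e_i)}e_i$, so that $\tilde v(\mathfrak a)=-m\vp_\chi(v)$. Let $\cY$ be an equivariant log resolution of $\mathfrak a$ and of $\Delta\times\bA^1+X\times\{0\}$. The free part $H$ of $\dv s_t$ on $\cY$ is a general member of a free linear system. Let $B_\cY$ be the sum of the strict transform of $\Delta$, the horizontal exceptional divisors, $\cY_{0,\rm red}$, and $\frac1{\eps m}H$. The pair $(\cY,B_\cY)$ is log smooth and lc.

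The pairs $(\cY,B_\cY)$ and $(\cX,B+\cX_0)$ have the same log canonical ring over $\CC[\![t]\!]$. Indeed, both rings consist of the log pluricanonical forms of the generic fibre with at most logarithmic poles along all divisors over $t=0$. So $\cY\dashrightarrow\cX$ is a birational contraction. Hence every component $F$ of $\cX_0$ is a component of $\cY_0$. It follows that $\ord_F=\tilde v_F$ for some $v_F$, and that $\ord_F(s_t)=-m\vp_\chi(v_F)$.

At the generic point of $F$, the divisor $K_\cX+B$ is therefore $L/\eps+(A(v_F)+\vp_\chi(v_F)/\eps)F$. The section ring of $\mathcal L$ is cut out by conditions along the invariant valuations $\tilde v_F$, so $(\cX,\mathcal L)$ is the completion of a normal ample test configuration. Its function $\psi$ satisfies $\psi(v_F)=\vp_\chi(v_F)+\eps A(v_F)$. For an arbitrary $v$, the log discrepancy of $(\cX,B+\cX_0)$ at $\tilde v$ is
\[
A(v)-\frac{\tilde v(s_t)}{\eps m}-\frac{\psi(v)}\eps .
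\]
This is nonnegative, and $\tilde v(s_t)\ge-m\vp_\chi(v)$. So $\psi$ satisfies \eqref{env}.

Since the $c_i$ are general, $k\,w(\chi)+d\bar\chi$ is the largest order of pole at $t=0$ of $\theta(s_t)$ for $\theta\in W$. The sections in $W$ generate $k\Lambda$ at the point $\cX_0$ of $\cK$. So this order is the weight of the Deligne pairing $k\,e(K_\cX+B)$ of the test configuration, which is $k\E(\psi)/\eps$. As $d=k/(\eps m)$, we get \eqref{wformula}.

Invariance under $\TT$ follows from uniqueness. For integral $\xi$, the arc of $\chi_\xi$ is the image of the arc of $\chi$ under the automorphism $\xi(t)^{-1}$ of $(X,\Delta,L)$. The two stable families are therefore isomorphic, and the section lattices differ by $\xi(t)^{-1}$. This is the twist.
\end{proof}

\section{Weights and the Mabuchi functional}\label{s-mab}

The following two classes are ample:
\[
P-(1-c\eps)L=\eps(cL-K),\qquad L-(1-c\eps)P=\eps(cL+(1-c\eps)K).
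\]
So multiplication by $1-c\eps$ sends $\cH(L)$ into $\cH(P)$, and $\cH(P)$ into $\cH(L)$. We write $\E_P$ and $\MA_P$ for the functionals on $\cH(P)$.

Let $\psi\in\cH(L)$ with $\psi\le0$, and put $g=(1-c\eps)\psi\in\cH(P)$. Then
\[
P_g=L_\psi-\eps(cD_\psi+K)=(1-c\eps)L_\psi+\eps(cL-K).
\]
We expand the first expression using (P4) and $(P^n)=(L^n)(1+\eps\bar S+O(\eps^2))$. This gives
\begin{equation}\label{expand}
\E_P(g)=\E(\psi)-\eps\big(\M(\psi)-\Ent(\psi)\big)-c\eps\int\psi\,\MA(\psi)+O(\eps^2|\E(\psi)|).
\end{equation}
The second expression gives
\begin{equation}\label{measure}
\MA_P(g)\ge\vartheta\,\MA(\psi),\qquad\text{where }\vartheta=(1-c\eps)^n(L^n)/(P^n)=1-O(\eps).
\end{equation}

\begin{prop}\label{lower}
At every large level, for every $x\in\cP$ and every filtration $\chi$ of $V_x$,
\[
\M(\psi_\chi)\le w(\chi)+C\eps\|\chi\|,\qquad|\J(\psi_\chi)-\J_m(\chi)|\le C\eps\|\chi\|,
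\]
where $\|\chi\|=\J_m(\chi)+|w(\chi)|$.
\end{prop}
\begin{proof}
Normalize $\max\chi=0$. Write $\vp=\vp_\chi$, $\psi=\psi_\chi$, $w=w(\chi)$ and $J=\J_m(\chi)=-S_m(\chi)$. Let $\Sigma$ be the support of $\MA(\psi)$. Evaluating \eqref{env} at the trivial valuation gives $\psi\le0$. By \eqref{wformula} we have $\E(\psi)=\eps w-J$, so $|\E(\psi)|\le\|\chi\|$.

\emph{Step 1: truncation.} Put $T=T(\eps/2)$. On $\Sigma$, Lemma \ref{MT} gives
\[
\eps A=\psi-\vp\le-\vp\le\tfrac\eps2A+TJ .
\]
Hence $\vp\ge-2TJ$ on $\Sigma$. Let $\chi'=\max(\chi,-2mTJ)$ and $\vp'=\vp_{\chi'}=\max(\vp,-2TJ)$. Then $\psi=\vp'+\eps A$ on $\Sigma$. For large $m$, Lemma \ref{cube} gives
\begin{equation}\label{trunc}
S_m(\chi)\le S_m(\chi')\le\E_P(\vp')+\eps^2J .
\end{equation}

\emph{Step 2: a lower bound for $\psi$.} Lemma \ref{MT} with $\delta=1/c$ gives $-c\vp'\le A+CJ$. So on $\Sigma$ we have $(1-c\eps)\vp'-\tau\le\psi$, where $\tau=C\eps J$. The left side lies in $\cH(L)$. By (P3), the inequality holds everywhere:
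\begin{equation}\label{onesided}
\psi\ge(1-c\eps)\vp'-\tau .
\end{equation}
In particular $-\tau\le\sup\psi\le0$. Since $\J(\psi)=\sup\psi+J-\eps w$, the second assertion follows.

\emph{Step 3: concavity.} Let $g=(1-c\eps)\psi$. By \eqref{onesided} and $\vp'\le0$, we have $\vp'-g\le\tau$ everywhere. On $\Sigma$ we have $\vp'-g=c\eps\psi-\eps A$. The measure $\MA_P(g)-\vartheta\MA(\psi)$ is positive, of mass $1-\vartheta$, by \eqref{measure}. So (P1) gives
\[
\E_P(\vp')-\E_P(g)\le\vartheta\Big(c\eps\int\psi\,\MA(\psi)-\eps\,\Ent(\psi)\Big)+(1-\vartheta)\tau .
\]
By (P4), $|\int\psi\,\MA(\psi)|\le C\|\chi\|$ and $\Ent(\psi)\le\M(\psi)+C\|\chi\|$. Adding \eqref{expand}, we obtain
\[
\E_P(\vp')\le\E(\psi)-\eps\vartheta\,\M(\psi)+C\eps^2\|\chi\| .
\]
With \eqref{trunc} and \eqref{wformula}, this reads $\vartheta\M(\psi)\le w+C\eps\|\chi\|$. The first assertion follows, since $\vartheta=1-O(\eps)$.
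\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}]
Put $a=\min(\sigma,1)\in[-C,1]$. Proposition \ref{lower} gives
\[
w\ge a\J_m-C\eps(\J_m+|w|).
\]
For small $\eps$ this implies $w\ge-C\J_m$. Hence either $w\ge\J_m$, or $|w|\le C\J_m$. In both cases $w\ge(a-C\eps)\J_m$. This is the lower bound for $\sigma_{\eps,m}$.

For the upper bound, let $\psi\in\cH(L)$ satisfy $\sup\psi=0$, $\J(\psi)=1$ and $\M(\psi)\le1$. It suffices to show that $\sigma_{\eps,m}\le\M(\psi)+C\eps$. By (P4), $\Ent(\psi)\le C$ and $|\M(\psi)|\le C$. Let $g=(1-c\eps)\psi\in\cH(P)$. By \eqref{expand}, $\E_P(g)=-1+O(\eps)$.

Apply Lemma \ref{MT}(1) to the filtrations that (P2) attaches to $g$. We get $g\ge-T-\eps^2A$ with $T=2T(\eps^2)$. So $g'=\max(g,-T)$ satisfies $g\le g'\le g+\eps^2A$. By Lemma \ref{approx} applied to $g'$, for all sufficiently divisible $m$, independently of $x$ and $\psi$, there is a filtration $\chi$ of $V_x$ with
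\[
\vp_\chi\le g+2\eps^2A+\eps^2,\qquad S_m(\chi)\ge\E_P(g)-\eps^2,\qquad-\eps^2\le\max\chi/m\le0 .
\]
By (P1), \eqref{env} and \eqref{expand},
\begin{align*}
\E(\psi_\chi)&\le\E(\psi)+\int(\psi_\chi-\psi)\,\MA(\psi)\\
&\le\E(\psi)-c\eps\int\psi\,\MA(\psi)+\eps\,\Ent(\psi)+C\eps^2\le\E_P(g)+\eps\,\M(\psi)+C\eps^2 .
\end{align*}
Hence $w(\chi)\le\M(\psi)+C\eps$.

It remains to estimate $\J_m(\chi)$. We have $\J_m(\chi)\le-S_m(\chi)\le1+C\eps$. By the lower bound already proved, $w(\chi)\ge-C$. So $\J_m(\chi)\ge-\eps^2+\eps w(\chi)-\E(\psi_\chi)\ge1-C\eps$. Therefore $w(\chi)/\J_m(\chi)\le\M(\psi)+C\eps$.
\end{proof}

\begin{cor}\label{lsc}
The function $\min(\sigma,1)$ is lower semicontinuous on $\cP$ for the Zariski topology.
\end{cor}
\begin{proof}
By Theorem \ref{threshold}, it suffices to show that $\{\sigma_{\eps,m}\le a\}$ is closed in $Z$. Consider the compact set of real diagonal filtrations $\chi_1\ge\dots\ge\chi_N$ with mean zero and $\J_m=1$. For each of them, the condition $w\le a$ cuts out a linear subspace of the target of $\Theta$ that is stable under a Borel subgroup. Only finitely many subspaces occur, since each is a sum of weight spaces. Their $\mathrm{SL}_N$-saturations are closed, because the flag variety is proper. The set $\{\sigma_{\eps,m}\le a\}$ is the preimage of the union of these saturations.
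\end{proof}

\section{Correcting the linearization}\label{s-lin}

The class $\lambda_{\eps,m}$ is in general different from $\CM$. When $X$ has automorphisms, it may even have a nontrivial character. The next proposition allows us to remove the difference. The point is that $\mathcal W$ and $C$ do not depend on the level.

\begin{prop}\label{interior}
There are a neighbourhood $\mathcal W$ of $\CM$ in $\cT$ and a constant $C$ such that, at every large level, each class in $\mathcal W$ is the class of a covariant of weight at least $-C\J_m$.
\end{prop}

We prove it by bounding determinants of adjoint bundles from both sides. Let $\beta\ge c$ be an integer, and let $q$ be a multiple of $r$ that is large in terms of $\beta$. Put
\[
Q=q(K+\beta L),\qquad\cE=f_*Q .
\]
By Kawamata--Viehweg vanishing, $\cE$ is a vector bundle that commutes with base change. Let $\rho\ge1$ be its rank. The class $\hat e(Q)=e_1(Q)-q\beta\,e(L)$ lies in $\cT$. These classes span $\cT$, because the pairs $(q\beta,q)$ are Zariski dense.

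We will use resultants. The resultant of $\rho$ forms in $\Sym^p\cE^*\otimes\cN$ lies in
\[
(\det\cE)^{-p^\rho}\otimes\cN^{\rho p^{\rho-1}},
\]
whose class is a positive multiple of $\cN-p\,e_1(Q)$. It is nonzero exactly when the forms have no common zero on the projective bundle $\PP(\cE)$ of lines. This is the case for $\rho$ general members of a space of forms without common zeros.

\subsection{Positivity of direct images}
Put $\gamma=\beta/(1+\beta\eps)$, so that $K+\gamma P=(K+\beta L)/(1+\beta\eps)$.

\begin{lem}\label{wp}
For every rational $\delta>0$, the class $e_1(Q)+\delta\,e(K+\beta L)$ is ample on the coarse moduli space $U$ of $\cU_\gamma$.
\end{lem}
\begin{proof}
We extend $\det\cE$ to a nef class on a projective compactification of $U$. The compactification need not be normal or reduced.

\emph{Step 1: the extension.} Over $\cU_\gamma$ we have an isomorphism $kQ\cong k'(K_{X/S}+B)$ for some integers $k'>k$. We may take $k'$ so divisible that $\cE'=f_*\cO(k'(K_{X/S}+B))$ is a vector bundle on $\cK$ commuting with base change. The coarse space of $\PP(\cE')$ is projective, and $\cO(1)$ is relatively ample. So for suitable $j$ and a suitable multiple $\cN$ of $\Lambda$, the forms in $H^0(\cK,\Sym^j\cE'^*\otimes\cN)$ have no common zero on $\PP(\cE')$.

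Compose these forms with the power map $\cE\to\kappa^*\cE'$, $s\mapsto s^k$. We get forms of degree $p=jk$ on $\cE$ without common zeros. Their resultants generate $(\det\cE)^{-p^\rho}\otimes\cN^{\rho p^{\rho-1}}$, and so define a morphism $U\to\PP^a$. By Lemma \ref{fromU} there is also an immersion $U\to\PP^b$. Let $\overline U$ be the scheme-theoretic closure of $U$ in the product of $\PP^a$, $\PP^b$ and the coarse space of $\cK$. The formula
\[
\cO_{\PP^a}(1)=-p^\rho\,\bar\mu+\rho p^{\rho-1}\cN
\]
defines a $\QQ$-line bundle $\bar\mu$ on $\overline U$ that extends $\det\cE$.

\emph{Step 2: identification on an alteration.} Take an irreducible component of $\overline U_{\rm red}$. It has a smooth projective alteration $S$ carrying a stable family $f:(\cX,B)\to S$, such that over the complement of a normal crossing divisor this family comes from $\cU_\gamma$.

For every simple normal crossing divisor $\Gamma\subset S$, the pair $(\cX,B+f^*\Gamma)$ is lc by inversion of adjunction. So all non-klt centres of $(\cX,B)$ dominate $S$, and hence $(\cX,B)$ is klt. The same holds for the fibre powers $(\cX^{(l)},B^{(l)})$, which are again stable families with klt general fibre.

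The isomorphism $kQ\cong k'(K_{X/S}+B)$ extends $Q$ to a $\QQ$-divisor $\cQ$ with $k\cQ\sim k'(K_{\cX/S}+B)$. Its non-integral part is vertical, and the fibres of $f$ are reduced. After a Kawamata covering of $S$, we may therefore assume that $\cQ$ is integral.

As $\cQ$ is a $\QQ$-Cartier Weil divisor on a klt pair, $\cO(\cQ)$ is Cohen--Macaulay \cite[Corollary 5.25]{KM98}. It is thus flat over $S$, with Cohen--Macaulay restrictions to the fibres. The class
\[
\cQ-(K_{\cX/S}+B)\sim_\QQ(k'/k-1)(K_{\cX/S}+B)
\]
is $f$-ample, and it is nef by Theorem \ref{ksba}. So the higher direct images of $\cO(\cQ)$ vanish, and $\cE_S=f_*\cO(\cQ)$ is a vector bundle commuting with base change.

A nonzero vector in a fibre of $\cE_S$ is nonzero at some generic point of the reduced fibre of $f$. So its $k$-th power is nonzero. The resultants of Step 1 therefore generate $(\det\cE_S)^{-p^\rho}\otimes\cN^{\rho p^{\rho-1}}$ at every point of $S$. This shows that $\bar\mu$ pulls back to $\det\cE_S$.

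\emph{Step 3: nefness.} The $l$-fold external tensor power of $\cO(\cQ)$ is flat with Cohen--Macaulay fibres. So it is the divisorial sheaf $\cO(\cQ^{(l)})$ on $\cX^{(l)}$. Its direct image is $\cE_S^{\otimes l}$, and its higher direct images vanish. Kawamata--Viehweg vanishing on $(\cX^{(l)},B^{(l)})$ gives
\[
H^i(S,\cE_S^{\otimes l}\otimes K_S\otimes H)=0\qquad\text{for $i>0$ and $H$ ample.}
\]
By Castelnuovo--Mumford regularity, $\cE_S^{\otimes l}\otimes K_S\otimes H^{\dim S+1}$ is globally generated for all $l$, where $H$ is a fixed very ample bundle. Hence $\cE_S$ is nef, and so $\bar\mu$ is nef on $\overline U$.

Thus $\det\cE+\delta\overline H$ is ample on $U$ for every ample $\overline H$ on $\overline U$ and every $\delta>0$. By Lemma \ref{fromU}, a large multiple of $e(K+\beta L)$ minus $\overline H$ is ample on $U$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{interior}}
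Let $\cS\subset\cT$ be the set of classes $\lambda$ with the following property. For each neighbourhood of $\lambda$ there is a constant $C$ such that, at every large level, some class in that neighbourhood is the class of a covariant of weight at least $-C\J_m$. The set $\cS$ is closed, and is stable under positive rational combinations.

\emph{Claim 1: $\hat e(Q)\in\cS$.} By Lemmas \ref{wp} and \ref{fromU}(2), there is a covariant of class
\[
e_1(Q)+\delta\,e(K+\beta L)-(q+\delta)\beta\,e_m(P).
\]
Since $\gamma\le\beta$, its weight is at least $-(q+\delta)\beta\,T(\frac1{4\beta})\J_m$. As the level grows, $e_m(P)\to e(L)$. Letting $\delta\to0$ proves the claim.

\emph{Claim 2: $C_Q\CM-\hat e(Q)\in\cS$ for some $C_Q>0$.} By \eqref{alpha}, there is a rational $\eta>0$ such that $\eta\,v(s')\le A(v)/2$ for every nonzero $s'\in H^0(X,Q)$ and every point of $\cP$. Fix an integer $\gamma\ge c$; it is unrelated to the $\gamma$ of Claim 1. Over $\PP(\cE)$, consider the pairs
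\[
\Big(X,\ \Delta+\eta\dv s'+\frac\gamma m\dv s\Big),\qquad[s']\in\PP(\cE_x),\quad s\in V_x .
\]
Where they are klt they form a stable family, and $\Lambda$ pulls back to $e(K+\eta Q+\gamma P)+\eta\,\cO_{\PP(\cE)}(1)$.

Let $W$ be the space of sections of a very ample multiple $k\Lambda$. By Lemma \ref{pencil}, these sections extend to all $s$, as in Lemma \ref{fromU}. They give a linear map
\[
\iota:W\otimes V^{\otimes d}\longrightarrow\Sym^{k\eta}\cE^*\otimes\cN,\qquad d=k\gamma/m,\quad\cN=k\,e(K+\eta Q+\gamma P).
\]
Let $F$ be the subspace of Lemma \ref{MT} for $\delta=1/(4\gamma)$. By Lemma \ref{MT}(2), applied with $\Delta'=\Delta+\eta\dv s'$, the forms in $\iota(W\otimes F^{\otimes d})$ have no common zero on $\PP(\cE_x)$.

The resultant $\operatorname{Res}(\iota(y_1),\dots,\iota(y_\rho))$ is a homogeneous polynomial on $(W\otimes V^{\otimes d})^\rho$, and it does not vanish identically on $(W\otimes F^{\otimes d})^\rho$. The components of its polarization form a covariant of class
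\[
e(K+\eta Q+\gamma P)-\eta\,e_1(Q)-\gamma\,e_m(P),
\]
whose weight is at least $-\gamma T(\frac1{4\gamma})\J_m$. This bound does not depend on the level. Hence
\[
e(K+\eta Q+\gamma L)-\gamma\,e(L)-\eta\,e_1(Q)\in\cS .
\]
As $\gamma\to\infty$, this class tends to $(1+\eta q)\CM-\eta\,\hat e(Q)$. The claim follows with $C_Q=q+1/\eta$.

Now choose $Q_1,\dots,Q_l$ such that the $\hat e(Q_i)$ span $\cT$. The $2l$ vectors $\hat e(Q_i)$ and $C_{Q_i}\CM-\hat e(Q_i)$ lie in $\cS$. They span $\cT$, and their sum is a positive multiple of $\CM$. So there are neighbourhoods of these vectors, and a neighbourhood $\mathcal W$ of $\CM$, with the following property. If one rational class is chosen in each of the $2l$ neighbourhoods, then every class in $\mathcal W$ is a combination of them with bounded positive rational coefficients. By the definition of $\cS$, this proves the proposition.\qed

\section{Quasi-projectivity}\label{s-proof}

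\subsection{Proof of Theorems \ref{main} and \ref{moduli}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $x\in\cP$ be uniformly K-polystable, with torus $\TT$ and constant $\sigma_0\le1$. The weight of a cocharacter $\xi$ of $\TT$ on the fibre of $\CM$ is the Mabuchi functional of the corresponding product test configuration. It is nonnegative for both $\xi$ and $-\xi$. So $\TT$ acts trivially on this fibre.

\emph{Step 1: the basic covariant.} Let $\chi$ be a $\TT$-invariant filtration of $V_x$, and let $\eta>0$. Choose $\xi$ such that $\J((\psi_\chi)_\xi)$ is within $\eta$ of its infimum. By Proposition \ref{weight}, we then have $\M(\psi_{\chi_\xi})\ge\sigma_0\J(\psi_{\chi_\xi})-\eta$. Proposition \ref{lower} gives
\[
w(\chi_\xi)+C\eps|w(\chi_\xi)|\ge(\sigma_0-C\eps)\J_m(\chi_\xi)-\eta .
\]
So at every large level,
\begin{equation}\label{twisted}
w(\chi_\xi)\ge\tfrac14\sigma_0\,\J_m(\chi_\xi)-2\eta .
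\end{equation}

\emph{Step 2: a covariant for the CM line bundle.} Let $\mathcal W$ and $C$ be as in Proposition \ref{interior}, and fix a rational $\delta>0$ with $\delta C\le\sigma_0/32$. By \eqref{limit}, we can fix a large level at which
\[
\lambda'=\CM+\delta^{-1}(\CM-\lambda_{\eps,m})\in\mathcal W .
\]
Let $W_1$ be a covariant of class $\lambda'$ and of weight at least $-C\J_m$.

The Chow forms of $X$ and of $D$ give a covariant of some class $\mu$. Its morphism $\Theta$ is quasi-finite, because the embedded pair determines $L$ up to $m$-torsion. By Lemma \ref{fromU} with $\gamma=1/\eps$, there is a covariant of class $k\lambda_{\eps,m}-\mu$ for large $k$. Combining the two, we obtain a covariant $W_2$ of class $\lambda_{\eps,m}$ whose morphism is quasi-finite.

Now combine the basic covariant, $W_2$ and $W_1$ with coefficients $1-\delta'$, $\delta'$ and $\delta$, where $\delta'>0$ is very small. The result has class $(1+\delta)\CM$, and its morphism $\Theta:Z\to\PP(R)$ is quasi-finite. Here $R$ denotes the representation of $\mathrm{SL}_N$ in which the covariant takes values. By \eqref{twisted}, its weight $\tilde w$ satisfies
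\[
\tilde w(\chi_\xi)\ge\tfrac18\sigma_0\,\J_m(\chi_\xi)-2\eta .
\]
Twisting changes $\tilde w$ by the weight of $\xi$ on the class of the covariant, and this weight is zero. So $\tilde w(\chi_\xi)=\tilde w(\chi)$. Letting $\eta\to0$, we conclude that
\begin{equation}\label{final}
\tilde w(\chi)\ge\tfrac18\sigma_0\,\inf_\xi\J_m(\chi_\xi)\qquad\text{for all $\TT$-invariant }\chi .
\end{equation}

\emph{Step 3: the orbit is closed.} Let $z\in Z$ lie over $x$, and let $y\in R$ be a nonzero vector over $\Theta(z)$. Let $\TT'\subset\mathrm{SL}_N$ be the torus with the same image in $\mathrm{PGL}_N$ as $\TT$. It fixes $y$.

Suppose that the orbit of $y$ is not closed. By Kempf's theorem \cite[Corollary 4.5]{Kem78}, there is a one-parameter subgroup commuting with $\TT'$ under which $y$ has a limit outside its orbit. The corresponding filtration $\chi$ is $\TT$-invariant and has $\tilde w(\chi)\le0$. By \eqref{final}, $\chi$ is a twist of a constant filtration. The one-parameter subgroup then lies in $\TT'$ and fixes $y$, which is a contradiction. So $\Theta(z)$ is polystable.

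\emph{Step 4: an invariant section.} The map $[Z/\mathrm{SL}_N]\to[\PP(R)/\mathrm{SL}_N]$ is representable, separated and quasi-finite. By Zariski's main theorem \cite[Th\'eor\`eme 16.5]{LMB}, $\Theta$ factors equivariantly as an open immersion $Z\subset\overline Z$ followed by a finite morphism.

The point $z$ is polystable in the projective scheme $\overline Z$, and its orbit is disjoint from the closed invariant set $\overline Z\setminus Z$. So some $\cO(k)$ has an invariant section $\theta$ that vanishes on $\overline Z\setminus Z$ but not at $z$. The locus $Z_\theta=\overline Z_\theta$ is affine, and it contains the orbit of $z$ as a closed subset. A power of $\theta$ is a section of a positive multiple of $\CM$ on $\cP$. Hence $x\in\cP^{ss}$. The locus $\{\theta\ne0\}$ is saturated in $\cP^{ss}$, so $x$ is closed in $\cP^{ss}$.

\emph{Step 5: substacks.} Let $\cM$ be as in the statement. Each of its points specializes to a closed point, so $\cM\subset\cP^{ss}$. Let $\cM'$ be the scheme-theoretic closure of $\cM$ in $\cP^{ss}$. Its good moduli space is a closed subscheme of that of $\cP^{ss}$.

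Suppose that $x'\in\cM'$ has the same image as a point of $\cM$. The unique closed point of $\cP^{ss}$ over this image then lies in $\cM$, by what we have proved. It also lies in the closure of $x'$. As $\cM$ is open in $\cM'$, we get $x'\in\cM$. So $\cM$ is saturated in $\cM'$, and its good moduli space is an open subscheme of that of $\cM'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moduli}]
The locus $\cM=\{\sigma>0\}$ is open by Corollary \ref{lsc}. Theorem \ref{main} applies to it with trivial tori. So $\cM$ has a quasi-projective good moduli space $M$ on which $\CM$ is ample, and all points of $\cM$ are closed.

In this case \eqref{final} says that $\Theta(z)$ is stable, so the stabilizers are finite modulo scalars. Over an affine open subset of $M$, the stack with scalars removed is the quotient of an affine scheme by $\mathrm{PGL}_N$, with closed orbits and finite stabilizers. Such an action is proper \cite[Corollary 2.5]{MFK}. The stack is therefore separated and Deligne--Mumford, with coarse space $M$.
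\end{proof}

\subsection{Remarks on the polystable case}\label{remarks}
By Theorem \ref{main}, non-isomorphic uniformly K-polystable triples give distinct points of one quasi-projective scheme with ample CM line bundle. At triples with finite automorphism group, the set of these points is open. We do not prove that it is open at a triple with a positive-dimensional automorphism group. That would require showing that the nearby closed points of $\cP^{ss}$ are again uniformly K-polystable. It is the only part of the K-moduli conjecture for uniformly K-polystable klt pairs that is left open here.

We make no claim about K-stability that is not uniform, about pairs that are not klt, or about properness. The klt hypothesis enters mainly through Section \ref{s-alpha}.

\section{Appendix: Two uniform counting lemmas}\label{s-app}

In this section $\eps$ is fixed, and constants may depend on it. They do not depend on the point of $\cP$. Fix $\ell$ such that all multiples of $\ell P$ are very ample with no higher cohomology.

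\begin{lem}\label{cube}
Let $m$ be a multiple of $\ell$, and let $\chi$ be a filtration of $H^0(mP)$ with $-mT\le\chi\le0$. Then $S_m(\chi)\le\E_P(\vp_\chi)+CT/m$.
\end{lem}
\begin{proof}
The argument is a lattice point count, as in the theory of Okounkov bodies. Choose $y_0,\dots,y_n\in H^0(\ell P)$ such that the $y_j/y_0$ are local coordinates at a smooth point. Let $\nu(s)\in\mathbb N^n$ be the lexicographically smallest exponent in the expansion of a section $s$. We can choose the adapted basis $(e_i)$ so that the $\nu(e_i)$ are distinct.

Put $m'=m+n\ell$. The $q^nN$ sections
\[
e_i^q\,y_0^{nq-|a|}y_1^{a_1}\cdots y_n^{a_n}\in H^0(qm'P),\qquad a\in\{0,\dots,q-1\}^n,
\]
have distinct exponents $q\nu(e_i)+a$, so they are linearly independent. Consider the filtration that (P2) attaches to $\vp'=\frac m{m'}\vp_\chi$. It gives these sections values at least $q\chi(e_i)$, and it gives every section a value at least $-qmT$. Letting $q\to\infty$, we get
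\[
\E_P(\vp')\ge\frac m{m'}\big(\varrho\,S_m(\chi)-(1-\varrho)T\big),\qquad\varrho=\frac{n!\,N}{m'^n(P^n)}=1-O(1/m).
\]
Since $\vp'\le\vp_\chi+n\ell T/m$, the lemma follows.
\end{proof}

\begin{lem}\label{approx}
Let $\delta>0$. For all sufficiently divisible $m$ the following holds. If $g\in\cH(P)$ satisfies $-T\le g\le\sup g=0$, then there is a filtration $\chi$ of $H^0(mP)$ with
\[
\vp_\chi\le g+\delta(A+T),\qquad S_m(\chi)\ge\E_P(g)-\delta T,\qquad-\delta T\le\max\chi/m\le0 .
\]
\end{lem}
\begin{proof}
We work on the log resolutions $Y$ of Section \ref{s-alpha}, and omit pullbacks from the notation. Choose a very ample $H$ on $Y$ such that $G=K_Y+(n+1)H$ is very ample and $K_Y+G$ is effective. Choose a multiple $k_0$ of $\ell$ such that $k_0P-G$ and $k_0P-G-K_Y$ are effective. By Noetherian induction, these choices can be made in finitely many families.

After scaling, $T$ is a positive integer and $g(v)=-\tilde v(\mathfrak a)/q$. Here $\mathfrak a$ is an invariant ideal on $Y\times\bA^1$ that contains $t^{qT}$, and $qP\otimes\mathfrak a$ is globally generated.

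\emph{Step 1: approximation at a bounded level} (compare \cite[\S5]{BBJ21}). Let $k$ be a multiple of $\ell$. Put $G_k=kP+G$, and let $\mathfrak b=\mathcal J(\mathfrak a^{k/q})$ be the multiplier ideal. It contains $t^{kT}$. By Nadel vanishing and Castelnuovo--Mumford regularity, $G_k\otimes\mathfrak b$ is globally generated. So $u(v)=-\tilde v(\mathfrak b)$ belongs to $\cH(G_k)$. Subadditivity and the valuative description of multiplier ideals \cite[Chapter 9]{Laz04} give
\[
kg\le u\le\min(0,\ kg+A_Y+1).
\]
In particular $\sup u=0$. Expanding the intersection number that defines $\E_{G_k}(kg)$, we find
\[
\E_{G_k}(u)\ge\E_{G_k}(kg)\ge k\,\E_P(g)-CT .
\]

\emph{Step 2: counting sections.} For $j\ge1$, define a filtration $\chi_j$ of $H^0(Y,K_Y+jG_k)$ as follows: $\chi_j(s)$ is the largest integer $\lambda$ with $t^{-\lambda}s\in\mathcal J(\mathfrak b^j)$. Its values lie in $[-jkT,0]$.

Let $\cY\to Y\times\PP^1$ be an equivariant log resolution of $\mathfrak b$. On $\cY$, the class $\mathcal G=(G_k)_u$ is Cartier, and is nef and big over $\PP^1$. The direct image of $K_{\cY/\PP^1}+j\mathcal G$ on $\PP^1$ is $\bigoplus_i\cO(\chi_j(e_i))$, and the higher direct images vanish. So the total weight $\sum_i\chi_j(e_i)$ is an Euler characteristic minus a rank. It is thus a polynomial in $j\ge1$, of degree at most $n+1$, in which $j^{n+1}$ has coefficient $\mathcal G^{n+1}/(n+1)!$.

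The values of this polynomial at $j=1,\dots,n+2$ are $O_k(T)$. Hence all its coefficients are $O_k(T)$, and
\[
\bar\chi_j=j\,\E_{G_k}(u)+O_k(T).
\]
The valuative description of $\mathcal J(\mathfrak b^j)$ gives
\[
\chi_j(s)-v(s)\le ju(v)+A_Y(v)+1\le jk\,g(v)+(j+1)(A_Y(v)+1).
\]
Since $\sup u=0$, there is $0\ne s_1\in H^0(Y,G_k)$ that lies in $\mathfrak b$. For any $0\ne s_2\in H^0(Y,K_Y+G_k)$ we have $\chi_j(s_1^{j-1}s_2)\ge-kT$.

\emph{Step 3: return to $X$.} Put $m=j(k+k_0)$. The divisor $mP-K_Y-jG_k$ is effective. Multiplying by one of its sections embeds $H^0(Y,K_Y+jG_k)$ in $H^0(X,mP)$, with codimension $(O(1/k)+O_k(1/j))N$. Let $\chi$ be the direct sum of $\chi_j$ on the image and the constant filtration $-mT$ on a complement. Then
\begin{gather*}
\vp_\chi\le g+\frac{k_0T+2A_Y+2}k,\qquad-\frac Tj\le\frac{\max\chi}m\le0,\\
S_m(\chi)\ge\E_P(g)-O(T/k)-O_k(T/j).
\end{gather*}
By \eqref{AY}, it remains to take first $k$ and then $j$ large.
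\end{proof}

\end{document}
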